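\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{prop*}{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\CP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\Ph}{\Phi}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
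\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title[A counterexample to Singer's conjecture]{The Anti--Self--Dual
Deformation Complex:\\ A Counterexample to Singer's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{conformally invariant differential operators, anti--self--dual
metrics, deformation complex, Singer's conjecture}

\begin{abstract}
We construct a closed anti--self--dual four--manifold of positive scalar
curvature on which the linearised self--dual Weyl curvature is not
surjective. This disproves a conjecture attributed to I.\,M.~Singer. The
obstruction is effective, in that the conformal structure has infinitesimal
deformations which cannot be integrated. The manifold is a connected sum of
copies of $S^1\times S^3$ and $\CP$, and the metric is obtained by attaching
thin handles to a collapsing family of Joyce metrics. (The simply connected
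case of the conjecture is not settled here.)
\end{abstract}
\maketitle

\section{Introduction}
Conformally invariant differential operators can be produced in great
generality, for example via BGG sequences \cite{CSS,CD} or via curved
Casimir operators \cite{CGS}. Much less is known about their kernels and
cokernels on curved manifolds. On an anti--self--dual (ASD) four--manifold,
parts of the BGG sequences form elliptic complexes, see \cite{CS}. The most
important one starts with the conformal Killing operator, which is among the
examples of \cite{CGS}, and continues with the linearisation $D$ of the
self--dual Weyl curvature. It governs the deformations of the structure
\cite{KK}. The manifold is called \textit{unobstructed} if $D$ is
surjective, or equivalently, if the tangent sheaf of its twistor space has
trivial second cohomology. This is the usual hypothesis for smoothness of the
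deformation space and for the connected sum theorems of \cite{DF,Floer}.

A conjecture attributed to I.\,M.~Singer asserts that every closed ASD
manifold with positive Yamabe constant is unobstructed, see \cite{GG}. It is
known for Einstein metrics, for the conformally flat metrics on connected
sums of copies of $S^1\times S^3$ \cite{LeBrun92,ES}, and for the explicit
metrics of \cite{LeBrun91}. Using tractor calculus, Gover and Gursky
\cite{GG} proved it when the Euler characteristic, signature and Yamabe
constant satisfy $2\chi+3\tau\geq-Y^2/24\pi^2$.

In this article we show that the conjecture is false. The starting point is
an explicit family of ASD orbifolds of positive scalar curvature, which
collapses as a parameter $t$ tends to infinity. In the part of the complex
which is odd under a certain symmetry, these orbifolds have no cohomology.
However, up to errors of order $1/t$, they have one deformation and one
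obstruction, and the two are visible in different places. Joining these
places by a thin handle couples them, and rotating the handle changes the
sign of the coupling. Hence the coupling vanishes for some rotation.

The handle has deformations of its own, and the obstruction survives only if
it is uncoupled from all of them. We arrange this by attaching small copies
of $\CP$ at points where the symmetry prevents them from contributing odd
deformations. Their sizes then serve as free parameters.

The explicit metrics come from the ansatz of Joyce \cite{Joyce}. Infinite
superpositions of his basic solutions occur in \cite{CaS}, and closely
related metrics on Inoue surfaces are studied in \cite{FP}. The analysis on
necks follows \cite{Floer,KS,AV}, and the idea of using copies of $\CP$ to
solve finitely many residual equations is due to Taubes \cite{Taubes}.

\section{A collapsing family of anti--self--dual metrics}\label{2}

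\subsection{The deformation complex}\label{2.1}
On an oriented conformal four--manifold of Riemannian signature, let $\cS$ be
the bundle of tracefree symmetric endomorphisms, and $\cW$ the bundle of
self--dual Weyl tensors with one upper index. The pairing
$\int\langle U,\eta\rangle$ of sections of $\cW$ is conformally invariant. We
also view $U$ as a tracefree quadratic form on self--dual two--forms. For
$\om$ of unit length, $U(\om,\om)$ is then a density of weight $-2$.

For $h\in\Ga(\cS)$, let $W(h)$ be the self--dual Weyl curvature of
$g(e^h\,\cdot\,,\cdot)$, transported to $\cW$ by the isometry $e^{h/2}$. Let
$D$ be the derivative of $W$ at $0$, and $\cK$ the conformal Killing
operator. If $g$ is ASD, we obtain the elliptic complex
$$
\Ga(TM)\overset{\cK}{\longrightarrow}\Ga(\cS)
\overset{D}{\longrightarrow}\Ga(\cW)
$$
with cohomology $H^0,H^1,H^2$ and index $\dim H^0-\dim H^1+\dim H^2$. On
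$\R^4$, the adjoint $D^*U$ is a multiple of $\p^c\p^dU_{acbd}$, and $DD^*$ is
a non--zero multiple of $\Delta^2$. Both $S^4$ and $\CP$ have $H^1=H^2=0$,
with $H^0$ equal to $\fg:=\mathfrak{so}(5,1)$ and $\mathfrak{su}(3)$,
respectively.

\begin{thm*}
There is a finite connected sum of copies of $S^1\times S^3$ and $\CP$ which
carries an ASD metric of positive scalar curvature with $H^2\neq0$. The
metric can be chosen in such a way that some element of $H^1$ is not tangent
to any curve of ASD conformal structures.
\end{thm*}

We work with orbifolds and pass to a finite cover at the very end. Each
orbifold will be the quotient of a manifold by a discrete group endowed with
a character $\chi$ with values in $\{\pm1\}$. Sections upstairs are called
\textit{even} if they are invariant, and \textit{odd} if they transform by
$\chi$. Cut--off functions and other auxiliary choices are always made
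equivariantly.

\subsection{Metrics with torus symmetry}\label{2.2}
Let $z=x+iy$ range over the upper half plane, and $\theta$ over a torus
$T^2=\R^2/2\pi\Lambda$. Two pointwise independent $\R^2$--valued functions
$\ph_1(z),\ph_2(z)$ can be viewed as vector fields along the tori. Let $g$ be
the metric for which $y\p_x,y\p_y,\ph_1,\ph_2$ are orthonormal. Put
$\Ph:=\ph_1-i\ph_2$, and define complex functions $\al,\be$ by
$$
\p_{\bar z}(\Ph/y)=(\al\Ph+\be\bar\Ph)/y .
$$
A section $\eta$ of $\cW$ which is invariant under the torus and under
$\theta\mapsto-\theta$ has one complex and one real component. We denote them
by $\eta'$ and $\eta''$, and measure them in the metric $y^2g$.

\begin{prop*}
With a suitable constant normalisation, the components of the self--dual Weyl
curvature are
$$
\eta'=\p_{\bar z}\be-2\al\be,\qquad \eta''=\Re\p_z\al-2|\be|^2 .
$$
\end{prop*}
\begin{proof}
Put $\Psi=\Ph/2y$ and consider the vector fields
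\begin{align*}
L_1&=\p_{\bar z}+\zeta\bar\Psi+\zeta(\al+\zeta^2\bar\be)\p_\zeta,\\
L_2&=\Psi-\zeta\p_z+(\be+\zeta^2\bar\al)\p_\zeta .
\end{align*}
Their projections span one of the two families of null planes, and this fixes
our orientation. With $\eta',\eta''$ as stated, one computes
$$
[L_1,L_2]=(\al+\zeta^2\bar\be)L_2+
(\eta'+2\zeta^2\eta''+\zeta^4\bar\eta')\p_\zeta .
$$
The coefficients of $\p_\zeta$ in $L_1,L_2$ are the only ones for which the
commutator lies in the span of $L_1,L_2,\p_\zeta$. Hence $L_1,L_2$ span the
twistor distribution, whose Frobenius tensor is the self--dual Weyl quartic,
see \cite{AHS}.
\end{proof}

In particular, $g$ is ASD if $\al=\be=-i/4y$. This is Joyce's equation
\begin{equation}\label{joyce}
\cJ\Ph:=\p_{\bar z}\Ph-\tfrac{i}{4y}(\Ph-\bar\Ph)=0 .
\end{equation}
Its basic solutions are $1$ and $(\bar z-c)/|z-c|$ for $c\in\R$. We use two
facts from \cite{Joyce}, see also section 3 of \cite{CaS}. First, the metric
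$y|\ph_1\wedge\ph_2|g$ is scalar--flat K\"ahler. Secondly, suppose that near
a point of the real axis
\begin{equation}\label{bdry}
\Ph=2\p_z\big(\tfrac12ru+xn+y^2F(x,y^2)\big),\qquad r=|z-c|,
\end{equation}
with $F$ smooth. Assume either that $u=0$, $n\in\Lambda$ is primitive and
$|\ph_1\wedge\ph_2|\asymp y$, or that $n\pm u/2$ is a basis of $\Lambda$ and
$|\ph_1\wedge\ph_2|\asymp y/r$. Then the K\"ahler metric extends smoothly to
the manifold obtained by collapsing, over the real axis, the circles
generated by the boundary values of $\Ph$. In the second case, $c$ is called
a \textit{corner}. It corresponds to a fixed point of the torus.

\subsection{The family}\label{2.3}
Let $\mu=(1+\sqrt5)/2$ and $n_k=(\mu^k,(-\mu)^{-k})$ for $k\in\Z$. Since
$n_{k+1}=n_k+n_{k-1}$, any two consecutive vectors are a basis of the same
lattice $\Lambda$. For $\la>\mu$ put
$$
t:=\tfrac12(1-\mu/\la)^{-1},\qquad x_k:=-(-\la)^k,
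$$
and define a solution $\Ph=(\Ph^+,\Ph^-)$ of \eqref{joyce} by
$$
\Ph^+(z)=\frac12\sum_{k\in\Z}\mu^k\Big(\frac{\bar z-x_k}{|z-x_k|}+\sgn x_k\Big),
\qquad \Ph^-(z)=\frac{\bar z}{|z|}\,\overline{\Ph^+(1/\bar z)} .
$$
Between $x_{k-1}$ and $x_{k+1}$, its boundary value is $(-1)^kn_k$. The
tensor $\ph_1^2+\ph_2^2$ is invariant under
\begin{align*}
\ga_0(z,\theta^+,\theta^-)&=(-\la\bar z,\ \mu\theta^+,\ -\mu^{-1}\theta^-),\\
\ga_1(z,\theta^+,\theta^-)&=(1/\bar z,\ \theta^-,\ \theta^+).
\end{align*}
We are interested in $t\to\infty$. By symmetry, it suffices to prove
estimates for $|z|$ in a fixed compact interval of $(0,\infty)$, and to
consider the corner $x_0=-1$.

For large $k$, the bracket in the series equals $-iy/|x_k|+O(x_k^{-2})$. Thus
\begin{equation}\label{expand}
\Ph=t\Ph_0+O(1),\qquad
\Ph_0=\Big(-iy,\frac{iy\bar z}{|z|^3}\Big)=2\p_z\Big(\frac{y^2}2,\frac x{|z|}\Big).
\end{equation}
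Since $\Im(\overline{\Ph_0^+}\Ph_0^-)=y^3/|z|^3$, we get
$|\ph_1\wedge\ph_2|\asymp t^2$ away from the real axis. Near the axis, $\Ph$
has the form \eqref{bdry} with $F=tB+O(1)$ in $C^\infty$, where $B$ is
independent of $t$ and $B(x,0)=\frac12(1,-x^{-2}\sgn x)$. Hence
\begin{equation}\label{frame}
\begin{aligned}
\ph_1&=n+\tfrac{x-c}{2r}u+ty^2\p_xB+O(y^2),\\
\ph_2&=y\big(2tB+\tfrac1{2r}u+O(1+ty^2)\big).
\end{aligned}
\end{equation}
The first two terms of $\ph_1$ add up to a convex combination of the adjacent
boundary values. These values, as well as $\p_xB(x,0)=(0,|x|^{-3})$, have
negative wedge product with $B(x,0)$. Moreover, at the corner $-1$ we have
$u=(1,1)=2B(-1,0)$. So there is no cancellation, and
\begin{equation}\label{det}
|\ph_1\wedge\ph_2|\asymp y\,(t+|u|/r)(1+ty^2).
\end{equation}

For large $t$, we therefore obtain a smooth ASD manifold $\tilde X$. Let $G$
be the group generated by $\ga_0$, $\ga_1$, the map $\theta\mapsto-\theta$,
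and the $N$--torsion subgroup of $T^2$. Here $N$ is a large integer, which
will be fixed independently of $t$. Let $\chi(\ga_1)=-1$, and let $\chi$ be
trivial on the other generators. The group $G$ is virtually cyclic and
preserves the orientation, and $X:=\tilde X/G$ is a compact orbifold.

The metric $g_+:=|z|^{-1}y|\ph_1\wedge\ph_2|g$ is $G$--invariant. On torus
invariant functions, the Laplacian of the K\"ahler metric is a positive
multiple of $\p_x^2+\p_y^2+y^{-1}\p_y$. Applying it to $|z|^{-1/2}$, we see
that $g_+$ has non--negative scalar curvature. For torus invariant $f$, its
Yamabe form $\cY(f)=\int|\nabla f|^2+\frac16\mathrm{scal}\,f^2$ is a constant
multiple of
\begin{equation}\label{yamabe}
\int\Big(f_x^2+f_y^2+\frac{f^2}{4|z|^2}\Big)\frac{y\,dx\,dy}{|z|}.
\end{equation}

\subsection{Two almost flat regions}\label{2.4}
From now on, constants are independent of $t$ but may depend on $N$, unless
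stated otherwise. The exponent in a bound $t^{O(1)}$ is always absolute. We
put
$$
a:=t^{-1/8},\qquad R:=t^{1/100}.
$$

The element $\ga_0\ga_1$ has order four and fixes $p=i\sqrt\la$. It acts by a
half turn on the base and by a quarter turn on the fibre. By \eqref{expand},
in the coordinate $t(z-p)$ the metric $g_+$ converges to a flat orbifold
$$
E_1=(T^2\times\R^2)/(\Z_N^2\rtimes\Z_4)=\R^4/\Ga_1 .
$$
In the coordinate $t(z+1)$, the metric $tg_+$ converges smoothly near the
corner $-1$. So $ta^{-2}g_+$ converges there to $E_2=\R^4/\Ga_2$, where
$\Ga_2$ is the stabiliser of the corner.

On each $E_j$, let $\rho=(1+\mathrm{dist}^2)^{1/2}$, with the distance taken
from the central torus and from the origin, respectively. We identify the sets
$\{\rho<R\}$ equivariantly with subsets of $X$, using normal coordinates for
$E_2$, and put $\rho=R$ on the rest of $X$. By $\psi$ we denote a cut--off
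function of $\rho/R$ which equals $1$ for $\rho\leq R/2$ and is supported in
$\{\rho<R\}$.

\begin{lem*}
(1) The conformal class contains a torus invariant metric $\hat g$ with the
following property. The curvature, its covariant derivatives, and the
$C^1$--norms of the Killing fields $n_0,n_1$ are bounded independently of $t$
and $N$.

(2) It also contains a torus invariant metric $\bar g$ of uniformly bounded
geometry and volume $t^{O(1)}$, which agrees with $\hat g$ up to a factor
$t^{\pm O(1)}$. On $\{\rho<R\}$, it differs from the flat metric by
$O(t^{-1/5})$ in every $C^k$--norm.

(3) For a large absolute constant $K$, and in terms of $\bar g$, all
functions on $X$ satisfy
$\int\rho^{-K}(|\nabla f|^2+f^2)\lesssim\cY(f)\log t$.
\end{lem*}
\begin{proof}
(1) We take $\hat g=g$ for $y/|z|\geq2/t$ and $\hat g=tg_+$ for
$y/|z|\leq1/t$, and interpolate. Away from the real axis, the claim follows
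from \eqref{expand}. For $y\lesssim1/t$, rescale $z$ by $t$. By \eqref{bdry}
and \eqref{det}, this gives a precompact family of smooth metrics with a
fixed lattice.

In the remaining range, \eqref{frame} and \eqref{det} show that a vertical
vector $e$ has length
$$
|e|_g\lesssim\frac{|e|}{ty}+\frac{|e\wedge B|}{1+ty^2},
$$
which is bounded for fixed $e$. Each derivative $y^j\p^j\ph_i$ has the form
$O(ty)B+O(1+ty^2)$, and so has bounded length as well. Hence the structure
functions of the orthonormal frame, and all their derivatives along the
frame, are bounded.

(2) Away from the real axis, $g_+$ has bounded geometry. Near it,
\eqref{frame}, \eqref{det} and part (1) show that its curvature radius and
injectivity radius are $\gtrsim t^{-1/2}$. So we may take $\bar g=g_+$ near
$p$ and $\bar g=ta^{-2}g_+$ near the axis, interpolating the logarithm of the
conformal factor. The deviations from the flat metrics are $O(R/t)$ and
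$O(a^2R^2)$.

(3) Since $\mathrm{scal}(g_+)\geq0$, the form $\cY$ controls the gradient
with respect to $g_+$. To estimate $f^2$, we may replace $f$ by its quadratic
mean over the tori and use \eqref{yamabe}. Near $p$, the claim is then the
logarithmic Hardy inequality in $\R^2$. Near the corner, it is the Hardy
inequality in $\R^3$. Elsewhere we lose at most $t^{O(1)}$, which is absorbed
by $R^{-K}$.
\end{proof}

\section{The linearised operator on the collapsing family}\label{3}
We measure sections of $\cS$ in $C^{10,1/2}$ and sections of $\cW$ in
$C^{8,1/2}$, on unit balls of $\bar g$. The supremum of these local norms,
multiplied by $\rho^K$, is denoted by $\|\ \|_K$.

\subsection{Torus invariant sections}\label{3.1}
Let $\eta$ be torus invariant, even or odd, and zero near the real axis. Put
$\si=-\eta'/2\be$, and solve
\begin{equation}\label{w}
(y^2(\p_x^2+\p_y^2)-2)w=8y^2(\eta''-\Re\p_z\si)
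\end{equation}
using the Green's function of the hyperbolic plane. This function has a
logarithmic singularity, and it is $O((yy')^2|z-\bar z'|^{-4})$ away from the
diagonal. Suppose that
\begin{equation}\label{f}
\cJ\dot\Ph=f_\eta:=(\si+\tfrac12\p_{\bar z}w)\Ph+\be w\bar\Ph .
\end{equation}
Varying $\Ph$ by $\dot\Ph$ then gives $\dot\al=\si+\frac12\p_{\bar z}w$ and
$\dot\be=\be w$. By Proposition \ref{2.2}, the induced variation $h$ of the
conformal structure satisfies $Dh=\eta$. All these steps commute with $G$,
and
\begin{equation}\label{hbound}
|h|\lesssim|\dot\Ph|\,|\Ph|/|\ph_1\wedge\ph_2| .
\end{equation}

To solve \eqref{f}, we introduce the functional
$$
I(f):=\int_{1\leq|z|\leq\la}\Re(f^+\Ph_0^-)\,\frac{dx\,dy}{y}.
$$

\begin{lem*}
Let $f$ be even or odd. Suppose that $f=O(y)$, and that $\p_xf$ is locally
bounded and is $O(y)$ away from the corners. Then $\cJ\dot\Ph=f$ has a
solution of the same parity, which for $\la^{-1}\leq|z|\leq\la$ satisfies
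\begin{equation}\label{green}
|\dot\Ph(z)|\lesssim y\Big(t|I(f)|+
\int_{1/10\leq|z'|\leq10}\frac{|f(z')|\,dx'dy'}{|z-z'||z-\bar z'|}\Big).
\end{equation}
The induced variation $h$ is bounded on $X$, and the distribution $Dh$ has no
part supported over the real axis.
\end{lem*}
\begin{proof}
For a scalar right hand side, put
$(\dot\ph_1,\dot\ph_2)=\nabla(y^2F_5)+(y\p_yF_3,-y\p_xF_3)$. The equation
becomes
$$
\Delta F_5=2y^{-2}\Re f,\qquad \Delta F_3=2y^{-1}\Im f
$$
for axially symmetric functions on $\R^5$ and $\R^3$, respectively. The
Newtonian potentials give a solution operator which commutes with $\p_x$ and
with $z\mapsto-\la\bar z$. Its kernel is $O(y|z-z'|^{-1}|z-\bar z'|^{-1})$.
Expanding the potentials for $|z'|\geq2|z|$, the contribution of $f(z')$ is
$$
-\Ph_0^+(z)\,\Re\big(f(z')\Ph_0^-(z')\big)/y'+O\big(y|z||z'|^{-3}|f(z')|\big).
$$

We apply this operator to $f^+$, whose modulus is multiplied by $\mu/\la$
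under $\ga_0$. The main term on the annulus $\la^k\leq|z'|\leq\la^{k+1}$
contributes $-(\mu/\la)^kI(f)\Ph_0^+$, and these contributions add up to
$O(ty|I(f)|)$. The remainders, and the annuli with $k<0$, give uniformly
convergent geometric series. Defining $\dot\Ph^-$ by the symmetry $\ga_1$, we
obtain \eqref{green}.

In particular $\dot\Ph=O(y)$, and likewise $\p_x\dot\Ph=O(y)$ away from the
corners. There, the equation gives $\p_y\dot\ph_1=O(y)$ and
$\p_y(\dot\ph_2/y)=O(1)$. So the variation
$y^{-2}(\ph_1\dot\ph_1+\ph_2\dot\ph_2)$ is Lipschitz across the surfaces
lying over the real axis. Near the corners, $h$ is bounded by \eqref{det} and
\eqref{hbound}. Since $D$ has order two, this excludes terms supported on the
surfaces or at the corners.
\end{proof}

Such weak solutions suffice for our purposes. Indeed, let $h$ be bounded with
$Dh$ smooth. On the balls of a uniformly locally finite cover, solve
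$\cK^*\cK Y_i=\cK^*h$. By ellipticity, the sections $h-\cK Y_i$ and $Y_i-Y_j$
are smooth. For a partition of unity $\psi_i$, the section
$h-\cK(\sum\psi_iY_i)$ is therefore smooth, and its local norms are bounded
by those of $Dh$ and by the local suprema of $|h|$. We call this step
\textit{regularising} $h$.

\subsection{A right inverse of polynomial growth}\label{3.2}

\begin{lem*}
If $N$ is large enough, then on even and on odd sections, $D$ has a right
inverse of norm $t^{O(1)}$ with respect to $\|\ \|_0$.
\end{lem*}
\begin{proof}
Averaging over the torus commutes with $D$, so we treat its kernel and its
image separately. In the metric $\hat g$, the operator $DD^*$ is a multiple
of $(\nabla^*\nabla)^2$ plus terms of order at most two with bounded
coefficients. Integration by parts and interpolation give
$$
\|\nabla U\|_{L^2}\leq C(\|D^*U\|_{L^2}+\|U\|_{L^2}),
$$
with $C$ independent of $t$ and $N$. If $U$ has average zero, then all its
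torus weights are non--zero and divisible by $N$. By part (1) of Lemma
\ref{2.4},
$$
N\|U\|_{L^2}\leq\|\cL_{n_0}U\|_{L^2}+\|\cL_{n_1}U\|_{L^2}
\leq C(\|\nabla U\|_{L^2}+\|U\|_{L^2}).
$$
For large $N$, we conclude that $\|U\|_{L^2}\leq\|D^*U\|_{L^2}$. By elliptic
estimates, $D^*(DD^*)^{-1}$ has the required bound on such sections.

Now let $\eta$ be torus invariant. Take a tube of small fixed
$\bar g$--radius around the surfaces over the real axis. By the Poincar\'e
inequality, the Dirichlet problem for $DD^*$ on the tube is coercive. Solving
it and cutting off, we reduce to the case that $\eta$ vanishes for
$y<t^{-O(1)}$. Then $|f_\eta|\leq t^{O(1)}y$, so we can apply Lemma \ref{3.1}
and regularise.
\end{proof}

\subsection{An approximate obstruction and an approximate
deformation}\label{3.3}
We now fix a large $K$, such that $R^{K/4}$ dominates all the bounds
$t^{O(1)}$ which occur. Then we fix $N>4K$ for which Lemma \ref{3.2} holds.
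From here on, $\|\eta\|$ means $\|\eta\|_{4K}$ for even sections of $\cW$ and
$\|\eta\|_K$ for odd ones.

\begin{prop*}
There are finite dimensional spaces $\cP^\pm$ of even, respectively odd,
polynomial solutions of $D^*P=0$ on $E_1\sqcup E_2$, and spaces $\cO^\pm$ of
compactly supported sections of $\cW$ which are dual to them. For large $t$,
there are linear maps $Q^\pm$ and $\ka^\pm$ on $X$, the latter with values in
$\cO^\pm$, such that $|\ka^\pm\eta|\lesssim\|\eta\|$ and
\begin{gather}
DQ^\pm\eta=\eta-\ka^\pm\eta,\label{Q}\\
\int\psi\langle P,DQ^\pm\eta\rangle=O(R^{-1})\|\eta\|\qquad
\text{for }P\in\cP^\pm.\label{flux}
\end{gather}
Moreover, the following hold.

(1) $\|Q^+\eta\|_{2K}\lesssim\|\eta\|$.

(2) The space $\cP^-$ is spanned by a single section $U_\infty$, which is
non--zero and parallel on $E_1$ and zero on $E_2$. The local norms of
$Q^-\eta$ are $O(\log t)\|\eta\|$ on $\{\rho<R\}$, and $O(R^K)\|\eta\|$
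everywhere.

(3) There is an odd section $h_0$ of $\cS$ with $\|h_0\|_{-K}\lesssim1$, such
that $Dh_0$ is an element of $\cO^-$ of size $O(R^{-1})$. On bounded subsets,
$h_0=O(R^{-1})$ in $E_1$ and $h_0=\hat h+O(R^{-1})$ in $E_2$. Here $\hat h$
is a fixed polynomial solution of $D\hat h=0$, whose linearised
anti--self--dual Weyl curvature is not identically zero.
\end{prop*}
\begin{proof}
\textit{The even case.} Put $J=4K$, and let $\cP^+$ consist of the even
polynomial solutions of degree at most $J-5$. These are torus invariant (on
$E_2$ because $N>J$). So we can choose $\cO^+$ to consist of torus invariant
sections supported over $y>0$.

On the flat models, a section of order $\rho^{-J}$ which is orthogonal to
$\cP^+$ can be written as $Dh$ with $h=O(\rho^{5-J})$. Indeed, by finite
dimensional duality, we can first remove all its moments of order at most
$J-5$ by subtracting $D$ of a compactly supported section. Then we apply
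$D^*(DD^*)^{-1}$ and Taylor expand the fundamental solution of $\Delta^2$. On
$E_1$, the non--zero Fourier modes of that fundamental solution decay
exponentially.

Given $\eta$ on $X$, choose $\ka\in\cO^+$ such that $\psi\eta-\ka$ is
orthogonal to $\cP^+$, and let $h$ be the flat solution for $\psi\eta-\ka$.
The error $\eta-\ka-D(\psi h)$ has two parts. The one caused by cutting off
is $O(R^{5-J})\|\eta\|$. We remove it exactly by Lemma \ref{3.2}, which adds
a term of size $O(R^{-J/2})\|\eta\|$. The other part is caused by the
difference of the metrics, and has $J$--norm $O(t^{-1/5}R^5)\|\eta\|$. A
Neumann series now gives \eqref{Q}, \eqref{flux} and (1).

\smallskip
\textit{The odd case.} The same construction with $J=K$ reduces the problem
to finitely many fixed, odd, torus invariant sections $\eta$, compactly
supported over $y>0$ in $E_1$ or in $E_2$.

Suppose first that $\eta$ is supported in $E_1$. Then $\si$ and $\eta''$ are
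$O(t^2)$, and they are supported within distance $O(1/t)$ of the orbit of
$p$. Put $d=|z-p|+1/t$. By \eqref{w}, we have $|w|\lesssim1/d$ near $p$, and
$|w|+y|\nabla w|\lesssim y^2$ away from the orbit of $p$.

We next compute $I(f_\eta)$. Equation \eqref{joyce} implies
$\Re\p_{\bar z}(\Ph^+\Ph_0^-/y)=0$. Being odd, $w$ vanishes for $|z|=1$ and
$|z|=\la$. Hence integration by parts gives
$$
I(f_\eta)=\int\Re(\si\Ph^+\Ph_0^-)\frac{dx\,dy}y+
\int w\,\Im(\overline{\Ph^+}\Ph_0^-)\frac{dx\,dy}{4y^2}.
$$
Insert \eqref{expand}. The term of order $t$ in the second integral vanishes,
since under $z\mapsto-\la/z$ the function $y^3/|z|^3$ is even and $w$ is odd.
In the first integral, $\Ph_0^+\Ph_0^-$ is non--zero at $p$. Thus
\begin{equation}\label{I}
I(f_\eta)=t\int_{E_1}\langle U_\infty,\eta\rangle+O(1)
\end{equation}
for a fixed non--zero, parallel, odd section $U_\infty$. We fix one such
section $\eta_0$ with $\int\langle U_\infty,\eta_0\rangle=1$, and put
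$\cO^-=\R\eta_0$.

Before using \eqref{green}, we rotate the frame. Let $\vartheta$ be the
Newtonian potential of $4\Im\p_z\si$ in the $z$--plane, cut off at a fixed
distance from $p$, and extend it equivariantly. Then
$|\vartheta|\lesssim1/d$, and near $p$
$$
\p_z(\dot\al-i\p_{\bar z}\vartheta)=\eta''+4|\be|^2w .
$$
By the Cauchy integral formula, $|\dot\al-i\p_{\bar z}\vartheta|\lesssim1/d$.
The variation $i\vartheta\Ph$ does not change the metric, and
$I(\cJ(i\vartheta\Ph))=0$ by integration by parts. So we may replace $f_\eta$
by
$$
f_\eta-\cJ(i\vartheta\Ph)=(\dot\al-i\p_{\bar z}\vartheta)\Ph+
\be(w-2i\vartheta)\bar\Ph ,
$$
which is $O(t/d)$ near $p$ and $O(ty)$ elsewhere. The integral in
\eqref{green} is then $O(t\log t)$ near $p$ and $O(t)$ elsewhere.

Suppose next that $\eta$ is supported in $E_2$. Its support then lies at
height and distance $\asymp y_0:=a^2/t$ from the corner. We get
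$|w|+y|\nabla w|\lesssim(yy_0)^2(y_0+r)^{-4}$ and
$|\Ph|\lesssim(y_0+r)/y_0$, whence $|f_\eta|\lesssim yy_0(y_0+r)^{-3}$. So
$I(f_\eta)=O(1)$, which means that \eqref{I} holds again. The integral in
\eqref{green} is $O(1/(y_0+r))$.

In both cases, we subtract from $\eta$ the multiple of $\eta_0$ which makes
$I$ vanish, and apply Lemma \ref{3.1}. By \eqref{I}, the coefficient of
$\eta_0$ is $\int\langle U_\infty,\eta\rangle+O(1/t)$, which gives
\eqref{flux}. By \eqref{hbound}, we have $|h|\lesssim|\dot\Ph|/t$ near $p$,
and $|h|\lesssim|\dot\Ph|r/y$ for $r\leq1/t$. Hence $h$ is $O(\log t)$ in the
first region, $O(1)$ in the second, and $t^{O(1)}$ everywhere. Regularising,
we obtain (2).

\smallskip
\textit{The deformation.} Let $Z=x\p_x+y\p_y$. Then $Z\Ph$ is an odd solution
of \eqref{joyce}, which corresponds to the Lie derivative of the metric along
$Z$. It is singular at the corners. From it we subtract the singular terms
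$Z\p_z(ru)$, cut off at a fixed distance from each corner by functions which
are even in $y$. The result $\dot\Ph_1$ induces a smooth variation. The terms
which are cut off do not carry the factor $t$, so $\cJ\dot\Ph_1=O(y)$
uniformly in $t$.

By \eqref{I}, there is $c=O(1/t)$ with $I(cf_{\eta_0}-\cJ\dot\Ph_1)=0$. We
add to $\dot\Ph_1$ the solution for this right hand side, and regularise the
added term. This gives a section $h$ of size $t^{O(1)}$ with $Dh=c\eta_0$. On
$\{\rho<R\}$, the added term is $O(t^{-1}\log t)$. Near $p$, we remove the
contribution of $\dot\Ph_1$ by subtracting the Lie derivative along a
cut--off of $Z$.

Near the corner, put $\hat z=\hat x+i\hat y=t(z+1)$. Up to terms which
contribute $O(1/t)$ to $h$, we have
$$
\Ph=n+\frac{\overline{\hat z}}{2|\hat z|}u-i\hat yu,\qquad
\dot\Ph_1=-i\hat y\,(1,-1),\qquad n=-\tfrac{\sqrt5}2(1,-1).
$$
The hyperbolic Killing field $\hat z^2\p_{\hat z}+\text{c.c.}$ is odd, and it
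lifts to a smooth vector field near the corner. It acts on solutions of
\eqref{joyce} by differentiation plus multiplication by $i\hat y$. So it
sends $\Ph$ to $i\hat yn+(\hat y^2-2i\hat x\hat y)u$. Subtracting the Lie
derivative along a cut--off multiple of this field, we replace $\dot\Ph_1$ by
a non--zero multiple of $(\hat y^2-2i\hat x\hat y)u$.

Since $|\hat z|\lesssim a^2\rho^2$, this induces $a^4\hat h+O(a^6\rho^6)$,
where $\hat h\neq0$ is homogeneous of degree four. We put $h_0=a^{-4}h$, and
the estimates in (3) follow from $a^{-4}/t=t^{-1/2}$.

If the linearised Weyl curvature of $\hat h$ vanished, then $\hat h=\cK Y$
for a homogeneous vector field $Y$ of degree five. By averaging, we could
take $Y$ to be horizontal and torus invariant. The variation $\hat h$
preserves both the conformal structure of the base and $|\be|$. So $Y$ would
be a Killing field of $|\be|^2|dz|^2$, which is a multiple of the hyperbolic
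metric. These fields are at most quadratic in $\hat z$, while $Y$ is cubic.
This contradiction completes the proof.
\end{proof}

\section{Conformally flat attachments}\label{4}
Everything in this section is independent of $t$. By a \textit{field} we mean
a solution of $D^*U=0$ on a conformally flat space.

\subsection{The effect of a blow up}\label{4.1}
Let $\om$ be the unit K\"ahler form of a complex structure on $\R^4$. The
Burns metric, with potential $|x|^2+s\log|x|^2$, is conformal to $\CP$ minus
a point. It has the form $g_{\mathrm{flat}}+sh_\om$, with $h_\om$ homogeneous
of degree $-2$. The self--dual Weyl curvature of a K\"ahler metric is a
non--zero multiple of $\mathrm{scal}\,(\om\otimes\om)_0$, and
$\Delta^2\log|x|$ is a non--zero multiple of the delta function. So $Dh_\om$
is a non--zero multiple of $(\om\otimes\om)_0$ times the delta function.

Cut off $h_\om$ at a fixed radius, and let $\Theta$ be the smooth error in
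$Dh_\om=0$ which this causes. Then every field $U$ on the ball satisfies
\begin{equation}\label{burns}
\int\langle U,\Theta\rangle=c_0\,U(0)(\om,\om),\qquad c_0\neq0 .
\end{equation}

A point of a conformally flat orbifold will be called \textit{special} if its
isotropy group is generated by a quarter turn about a round two--sphere, and
$\chi=-1$ on this generator. The self--dual part of the area form of the
sphere determines a unit form $\pm\om$, and we can blow up equivariantly with
respect to it. On both $\fg$ and $\mathfrak{su}(3)$, the quarter turn has
only the eigenvalues $1$ and $\pm i$. So neither of these spaces has odd
elements.

\subsection{An orbifold which detects jets}\label{4.2}

\begin{lem*}
For every $k$, there is a compact conformally flat orbifold $S=\Omega/\Ga_3$,
with $\Omega\subset\R^4\cup\{\infty\}$, which has the following properties.

(1) It is an iterated connected sum, at special points, of finite quotients
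of $S^4$. Its Yamabe form is positive, and $D$ is surjective on even and on
odd sections. The ball $\{|x|>1/2\}$ around $\infty$ embeds into $S$.

(2) There are special points $q_1,\dots,q_l$ and numbers $s^0_i>0$ such that,
on polynomial fields $P$ of degree at most $k$, the functionals
$$
\cR_i(P):=\sum_{\ga\in\Ga_3}(\ga^*P)(q_i)(\om,\om)
$$
have trivial joint kernel and satisfy $\sum s^0_i\cR_i=0$.
\end{lem*}
\begin{proof}
We start with the group generated by a quarter turn about a small sphere, and
enlarge it by Klein--Maskit combinations along small balls. If these balls
are small enough, then $\sum|\ga'|^2$ remains finite, so the series converge.
Property (1) is preserved by the usual arguments for thin necks, which are
recalled in \ref{5.1} and \ref{5.4}.

Suppose that $P\neq0$ is annihilated by the functionals at all special
points. The field $T=\sum\ga^*P$ is non--zero, since $T-P$ decays at
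infinity. Choose flat coordinates centred at a special point, in which its
sphere is a plane $\Sigma$. Let $T_j$ be the lowest term of the Taylor series
of $T$, of degree $j$. It is $\Z_4$--invariant, and $T_j(\om,\om)=0$ along
$\Sigma$.

A point $x\notin\Sigma$ lies in a unique three--plane containing $\Sigma$.
Consider the spheres in this three--plane which pass through $x$ and are
centred on $\Sigma$. Their forms $\om$ at $x$ are dense among all unit
self--dual forms. So we find such a sphere $\Sigma'$, and a generic point
$x\in\Sigma'$, with $T_j(x)(\om,\om)\neq0$.

The spheres $\Sigma$ and $\Sigma'$ meet orthogonally in a circle. Hence the
quarter turns about them generate an octahedral group, whose sign character
extends $\chi$. We shrink this configuration by a factor $\ep$ and amalgamate
over $\Z_4$. The orbit of $x$ under the octahedral group consists of its
$\Z_4$--orbit and two points of $\Sigma$. So, in the scale of the new
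summand, the functional at the new special point takes on $P$ the value
$$
\ep^{j+2}\big(4T_j(x)(\om,\om)+O(\ep)\big).
$$
The old functionals change by $O(\ep^{j+2})$ on $P$. On arbitrary
polynomials, their changes and the values of the new functional are
$O(\ep^2)$. For small $\ep$, the rank of the system of functionals therefore
increases. After finitely many steps, the joint kernel is trivial.

Next, the integral of $P(\om,\om)$ over any round two--sphere vanishes. To
see this, restrict $P$ to the three--plane containing the sphere. There it
becomes a tracefree symmetric tensor $P_{ab}$, and the purely normal
component of $D^*P=0$ reads as $\p^a\p^bP_{ab}=0$. With the centre as the
origin, the integral is a multiple of $\int x^b\p^aP_{ab}$ over the ball.
This is zero, since $\p^aP_{ab}$ has no flux through concentric spheres.

Unfolding the series, we conclude that the functionals integrate to zero over
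the set of special points of $S$. (The limit set has area zero, since
$\sum|\ga'|^2<\infty$.) As the functionals also span the dual space, zero is
an interior point of their convex hull. This proves (2).
\end{proof}

\subsection{The model and its deformations}\label{4.3}
Choose points $p_1\in E_1$ and $p_2,p_3\in E_2$ with trivial isotropy. We
require that the linearised Weyl curvature $\hat W$ of $\hat h$ is non--zero
at $p_2$. After a constant rescaling, we may assume that the balls of radius
two around these points are embedded, disjoint, and miss the supports of
$\cO^\pm$.

For small $m>0$ and $\tau\in[0,1]$, we join $p_1$ to $p_2$ by the conformal
map
$$
x\mapsto mA_\tau\bar x/|x|^2 .
$$
Here the bar is quaternionic conjugation, and $A_\tau$ is a real analytic
path in $SO(4)$. Using $x\mapsto A\bar x$, we can pair $U_\infty$ with
$\hat W(p_2)$. This gives a non--zero function of $A$ with mean zero. We
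choose the path so that this function has opposite signs at the two ends.
Finally, we attach an orbifold $S$ from Lemma \ref{4.2} at $p_3$, by the
dilation with a factor $b\leq m^2$. The result is a conformally flat orbifold
$L$ with two ends. Its necks are given cylindrical metrics.

For $P\in\cP^\pm$, the Poincar\'e series of $P$, twisted by $\chi$ in the odd
case, defines a field $U_P$ on $L$. We put $U:=U_{U_\infty}$. To control
these series, let $T_i$ be the part of $U_P$ which is regular at $p_i$. The
remaining part near $p_1$ is the pull back of $T_2$, and vice versa. These
pull backs are $O(m^2|x|^{-4})$. The remaining part near $p_3$ is the sum of
the non--trivial $\Ga_3$--translates of $T_3$, which is $O(b^2|x|^{-4})$.

Summing over $\Ga_1$ and $\Ga_2$, we obtain a linear equation for the $T_i$,
which differs from $T_i=P$ by an operator of norm $O(m^2)$. We solve it in
bounded holomorphic functions on small complex balls. It follows that
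\begin{equation}\label{decay}
U_P-P=O(m^2\rho^{-2})\text{ on }E_1,\qquad
U_P-P=O(m^2\rho^{-4})\text{ on }E_2,
\end{equation}
away from the necks, and one more power of $\rho$ is gained for first
derivatives. For $b=0$, which means that $S$ is omitted, the solution is real
analytic in $m$ (up to and including $m=0$), in the gluing map and in the
lattice.

We next describe a $30$--dimensional space $V$ of odd deformations $h_v$ of
$L$. Changing the gluing at $p_1$ or $p_3$ by $\xi\in\fg$ gives
$h_v=\cK(\psi_i\xi)$, where $\psi_i$ is a fixed cut--off function at $p_i$.
The only odd conformal Killing fields on $E_1$ are the translations of
$\R^2$, and there are none on $E_2$ or on $S$. So at $p_1$ we restrict $\xi$
to a complement of these translations, which leaves $13+15$ dimensions. The
last two dimensions change the shape of the torus in $E_1$. They are given by
constant tracefree tensors along the fibres, from which we subtract a section
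in the image of $\cK$ so as to make them vanish near $p_1$.

On the double cover defined by $\chi$, each $h_v$ is tangent to a family of
conformally flat structures of the same kind. Differentiating the series $U$
along this family gives an even section $\dot U_v$, which is uniformly
bounded and is a field on $S$. Differentiating $\int\langle U,Dh\rangle=0$,
we get
\begin{equation}\label{second}
\int\langle U,W''(h_v,h)\rangle=-\int\langle\dot U_v,Dh\rangle
\end{equation}
for all even, compactly supported $h$. We define a linear map
$\cA:\cP^+\oplus V\to\R^l$ by
$$
\cA_i(P,v):=(U_P+\dot U_v)(q_i)(\om,\om),
$$
using a fixed scale on $S$.

\begin{prop*}
There are integers $k,\nu\geq1$ with the following property. For $S$ as in
Lemma \ref{4.2}, $b=m^{\nu+1}$, small $m$ and all $\tau$, every
$e\in\cP^+\oplus V$ satisfies
$$
|\cA e|\gtrsim m^\nu b^{k+2}|e|,\qquad
\big|\textstyle\sum s_i^0\cA_ie\big|\lesssim b^{k+3}|e| .
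$$
\end{prop*}
\begin{proof}
We first put $b=0$, and work on the domain of discontinuity of
$\Ga=\Ga_1*\Ga_2$. We claim that $\cL_\xi U=0$ implies $\xi=0$ for
$\xi\in\fg$. Since $U_\infty$ changes sign under a quarter turn of the
self--dual forms, it has three distinct eigenvalues $0,\pm c$. Now let
$\rho\to\infty$ in $E_1$ and use \eqref{decay}. The terms of linear growth
show that $\xi$ has no special conformal part. The constant terms show that
it contains no dilation and acts trivially on self--dual forms.

So $\xi$ is a translation plus an anti--self--dual rotation. In particular,
it vanishes at the fixed point of $\Ga_1$. The condition $\cL_\xi U=0$ is
$\Ga$--invariant, so $\xi$ vanishes on the infinite orbit of that point. A
non--zero vector field of this form has at most two zeros on $S^4$, which
proves the claim.

Write $v=(v',\xi)$, where $\xi$ is the component at $p_3$. Consider the germ
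at $p_3$ of
\begin{equation}\label{germ}
U_P+\dot U_{v'}+\cL_\xi U .
\end{equation}
Suppose that it vanishes, and continue it analytically, viewing $\dot U_{v'}$
as the derivative of the series on $S^4$. Let $c:\Ga\to\fg\otimes\chi$ be the
cocycle of $v'$. The field $U_P$ is invariant. The sum of the other two terms
fails to be invariant under $\ga$ by the Lie derivative of $U$ along
$\pm(c+\delta\xi)(\ga)$. By the claim, $c+\delta\xi=0$.

Restricting to $\Ga_1$ shows that the shape of the torus is unchanged. The
Mayer--Vietoris sequence of $\Ga_1*\Ga_2$ then shows that $v'=0$. Hence $\xi$
is an odd conformal Killing field on $E_2$, so $\xi=0$. Finally, $P=0$ by
\eqref{decay}.

Thus the map from $e=(P,v)$ to the germ \eqref{germ} is injective for
$0<m\leq m_0$. It is real analytic in $(m,\tau)\in[0,m_0]\times[0,1]$. The
sets on which its $k$--jet fails to be injective form a decreasing sequence
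of analytic subsets of this compact rectangle. Such a sequence is stationary
\cite{Frisch}, so for some $k$ the set is contained in $\{m=0\}$. By the
\L ojasiewicz inequality, the $k$--jet of \eqref{germ} has norm
$\gtrsim m^\nu|e|$ for some $\nu$.

Now attach $S$ with $b=m^{\nu+1}$. The regular part $T$ of $U_P+\dot U_v$ at
$p_3$ differs from \eqref{germ} by $O(b^2)|e|$. If $T^{(k)}$ is its Taylor
polynomial of degree $k$, then
$$
\cA_ie=b^2\cR_i\big(T^{(k)}(b\,\cdot\,)\big)+O(b^{k+3})|e| .
$$
Both estimates now follow from part (2) of Lemma \ref{4.2}.
\end{proof}

\subsection{The coupling through the handle}\label{4.4}
Extend $\hat h$ to $L$ by cutting it off in any way inside the unit balls
around $p_2$ and $p_3$.

\begin{lem*}
We have $\int_L\langle U,D\hat h\rangle=m^2F_0(\tau)+O(m^3)$, where
$F_0(0)F_0(1)<0$.
\end{lem*}
\begin{proof}
By Green's formula, the integral is a sum of boundary terms on the two unit
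spheres. The regular parts of $U$ do not contribute, and the term at $p_3$ is
$O(b^2)$. At $p_2$, the singular part of $U$ is $m^2$ times the image of
$U_\infty$ under an inversion, up to $O(m^3)$.

By homogeneity, this pairs only with the quadratic Taylor term of $\hat h$.
It annihilates the image of $\cK$, so the pairing depends only on
$\hat W(p_2)$. By $SO(4)$--equivariance, it is a multiple of the pairing used
to choose $A_\tau$. The multiple is non--zero by \eqref{burns}, since
inversion maps the tracefree part of $h_\om$ to a quadratic solution of
$Dh=0$.
\end{proof}

\section{The obstructed metric}\label{5}
We keep $k$, $\nu$ and $S$ fixed and let $m\to0$. We put $b=m^{\nu+1}$, let
$s$ be a sufficiently high fixed power of $b$, and define $t$ by $R=s^{-2}$.
In particular, $\log t\asymp\log(1/m)$. All estimates below are uniform in
$m$.

\subsection{Gluing}\label{5.1}
We make the metric of $X$ flat on fixed balls around the points $p_i$, which
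changes it by $O(R^{-1})$. Then we attach the handle and the orbifold $S$ as
in \ref{4.3}. Finally, we blow up the points $q_i$ as in \ref{4.1}, with
parameters $s_i$ such that $|s_i-ss_i^0|\leq ss_i^0/2$.

This gives a compact orbifold $M$ with a metric $g_0$, which depends
continuously on $\tau$ and the $s_i$. We use cylindrical scales on all necks,
and extend $\rho$ by a bounded function. Then
\begin{equation}\label{error}
W(0)=\textstyle\sum s_i\Theta_i+O(s^2).
\end{equation}
We extend $\psi$ by $1$ over the handle and over $S$. On the necks leading to
the copies of $\CP$, we cut it off in the middle, at distance about $s^{1/4}$
from $q_i$.

\begin{lem*}
There are maps $Q^\pm,\ka^\pm$ on $M$ which satisfy \eqref{Q} and the norm
bounds of Proposition \ref{3.3}, and such that
\begin{equation}\label{fluxM}
\int\psi\langle U_P,DQ^\pm\eta\rangle=O(s^{1/3})\|\eta\|\qquad
\text{for }P\in\cP^\pm .
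\end{equation}
\end{lem*}
\begin{proof}
On $\R\times S^3$, the operator $D$ has a bounded right inverse in unweighted
H\"older norms. Indeed, a section supported in a band of unit length can be
viewed on an annulus in $\R^4$. Applying $D^*(DD^*)^{-1}$ gives a solution
which is $O(|x|^{-2})$ at infinity. Subtracting $\cK$ of a cut--off linear
vector field makes it $O(|x|)$ at the origin. So it decays exponentially in
both directions, and we can sum over the bands. The same bound holds for
metrics which are uniformly close to the cylindrical one.

Given $\eta$, we first solve the equation on the necks in this way, and cut
off near their ends. The remaining error is supported at a fixed distance
from the gluing points. We treat it on $X$ by Proposition \ref{3.3}, and on
$S$ and $\CP$ by fixed right inverses. At each gluing point, we make the
solution $O(|x|)$ as above, and cut it off in the middle of the neck. The
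resulting error has norm $O(m^{1/2}\log t)\|\eta\|$. So a Neumann series
produces $Q^\pm$ and $\ka^\pm$.

Outside a fixed bounded part of $E_1\sqcup E_2$, the section $h=Q^\pm\eta$
agrees on $X$ with a section $h'$ to which \eqref{flux} applies. It therefore
suffices to estimate
$$
\int_M\psi\langle U_P,Dh\rangle-\int_X\psi\langle P,Dh'\rangle .
$$
On the outer region only $U_P-P$ occurs, and we can replace $D$ by the flat
operator at a cost of $O(R^{-1})\|\eta\|$. Now we integrate by parts, using
that $U_P$ and $P$ are fields. By \eqref{decay}, the cut--off at
$\rho\asymp R$ contributes $O(R^{-2}\log t)\|\eta\|$. Near $q_i$, the field
$U_P$ is $O(|x|^2)$ in the cylindrical scale, and the conformal structure
deviates from the flat one by $O(s|x|^{-2})$. So these regions contribute
$O(s^{1/2}\log t)\|\eta\|$, and \eqref{fluxM} follows.
\end{proof}

Products of sections with bounded $2K$--norm have bounded $4K$--norm. So the
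contraction mapping principle gives an even section $h_*=Q^+\eta_*$ with
$$
\|\eta_*\|=O(s),\qquad\|h_*\|_{2K}=O(s),\qquad\ka:=W(h_*)\in\cO^+ .
$$
Let $g_*$ be the corresponding metric, and $D_*$ the derivative of $W$ at
$h_*$. On odd sections, $(D_*-D)Q^-$ has norm $O(s\log t)$. Another Neumann
series gives maps $Q_*,\ka_*$ for $D_*$, with the same properties as
$Q^-,\ka^-$.

\subsection{The finite dimensional equations}\label{5.2}
We transfer the deformations $h_v$ to $M$. This needs an explanation only for
those which change the shape of the torus. The shape of the fibre over $z$ is
given by
$$
\Ph^-/\Ph^+=-\bar z/|z|^3+O(1/t),
$$
and the leading term is a local diffeomorphism. Hence, up to $O(R^{-1})$ on
$\{\rho<R\}$, both changes of shape are realised on $X$ by $\cK Y$. Here $Y$
is an odd, horizontal, torus invariant vector field supported near the orbit
of $p$, with bounded derivatives in $z$. We use $\cK Y$ in place of the
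constant tensors. Then $h_v$ is bounded, and $\|Dh_v\|=O(R^{-1})|v|$.

We also transfer $h_0$ to $M$, by making it $O(|x|)$ at the points $p_i$ and
cutting it off in the middle of the necks. Then $\|D_*h_0\|=O(m^{1/2})$.

\begin{prop*}
For small $m$, there is a compact connected set $\mathcal C$ of parameters
$(\tau,s_1,\dots,s_l)$ on which $g_*$ is ASD and $\ka_*D_*h_v=0$ for all
$v\in V$. On $\mathcal C$, the element $\ka_*D_*h_0\in\R\eta_0$ takes both
signs.
\end{prop*}
\begin{proof}
Define a linear functional $\mathcal F$ on $\cP^+\oplus V$ by
$$
\mathcal F(P,v):=\int\langle U_P+\dot U_v,\ka\rangle+
\int\langle U,\ka_*D_*h_v\rangle .
$$
It depends continuously on the parameters. By \eqref{decay}, the fields $U_P$
are still dual to $\cO^\pm$. So $\mathcal F=0$ implies first $\ka=0$, and
then $\ka_*D_*h_v=0$ for all $v$.

By \eqref{error}, we have $\ka=\sum s_i\Theta_i+Dh_*+O(s^2)$. Thus
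\eqref{fluxM} gives
$$
\int\langle U_P,\ka\rangle=\sum s_i\int\langle U_P,\Theta_i\rangle+O(s^{4/3}).
$$
Further, $D_*h_v=W''(h_v,h_*)+O(s^2)$ has norm $O(s)$. Using \eqref{fluxM},
and then \eqref{second} for $\psi h_*$, we get
\begin{align*}
\int\langle U,\ka_*D_*h_v\rangle
&=\int\psi\langle U,W''(h_v,h_*)\rangle+O(s^{4/3})\\
&=-\int\psi\langle\dot U_v,Dh_*\rangle+O(s^{4/3})\\
&=\int\langle\dot U_v,\textstyle\sum s_i\Theta_i-\ka\rangle+O(s^{4/3}).
\end{align*}
The errors in the second line are estimated as in the proof of \eqref{fluxM}.
Together with \eqref{burns}, this shows that
$$
\mathcal F=c_0\textstyle\sum s_i\cA_i+O(s^{4/3}).
$$

Put $\delta=m^\nu b^{k+2}$. For $e\in(\cP^+\oplus V)^*$, choose
$$
(s_i)=s\big(s^0+\cA(\cA^*\cA)^{-1}e\big).
$$
By Proposition \ref{4.3}, this is admissible for $e$ in a ball whose radius
is a fixed multiple of $\delta$. Moreover,
$$
(c_0s)^{-1}\mathcal F=e+O(b^{k+3}+s^{1/3})=e+o(\delta).
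$$
So for every $\tau$, this map has no zeros on the boundary of the ball and
has degree one. By the Leray--Schauder continuation principle, its zero set
contains a compact connected set $\mathcal C$ which meets both $\tau=0$ and
$\tau=1$.

Finally, \eqref{fluxM}, part (3) of Proposition \ref{3.3} and Lemma \ref{4.4}
give
$$
\int\langle U,\ka_*D_*h_0\rangle=m^2F_0(\tau)+O(m^3).
$$
This has opposite signs for $\tau=0$ and $\tau=1$.
\end{proof}

\subsection{Counting deformations}\label{5.3}

\begin{prop*}
At a point of $\mathcal C$, the odd part of $H^2$ is non--zero if and only if
$\ka_*D_*h_0=0$.
\end{prop*}
\begin{proof}
Put $\tilde h_v=h_v-Q_*D_*h_v$ and $\tilde h_0=h_0-Q_*D_*h_0$. Then
$D_*\tilde h_v=0$ and $D_*\tilde h_0=\ka_*D_*h_0$. If the latter is
non--zero, then $\eta_0$ lies in the image of $D_*$, so $D_*$ is surjective
on odd sections. Suppose now that it vanishes. We show that the odd index is
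$-30$, that the odd part of $H^0$ is zero, and that our $31$ deformations are
independent in $H^1$. This forces the odd part of $H^2$ to be non--zero.

\smallskip
\textit{The index.} By excision, the equivariant index of a connected sum is
the sum of the indices of the summands, minus one copy of $\fg$ (the gluing
parameters) for each neck.

In the half plane, join the boundary intervals labelled by $n_j$ and
$n_{j+1}$ by an invariant system of disjoint arcs. These arcs lift to
three--spheres, which exhibit $\tilde X$ as a chain of projective planes with
their standard torus actions. They are copies of $\CP$, since closed ASD
manifolds of positive Yamabe constant have $b^+=0$, see \cite{LeBrun86}.

Consider the elements which are invariant under $\Z_N^2$ and under
$\theta\mapsto-\theta$. In $\mathfrak{su}(3)$ there are none. Among the
gluing parameters, there is only the length of the neck. The length is
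preserved by the half turn which stabilises the neck, and $\chi=-1$ on this
half turn. So the odd index of $X$ is zero.

By \ref{4.1}, the summands of $S$, the blow ups, and the necks at special
points contribute nothing. Each of the two necks at points with trivial
isotropy contributes $-15$.

\smallskip
\textit{Independence.} Let $Y$ be an odd vector field whose infinitesimal
action on $[g_*]$ is $\tilde h_v+v_0\tilde h_0$. We have to show that $v$,
$v_0$ and $Y$ vanish. Let $L'$ be obtained from $L$ by truncating the ends at
a large fixed radius, and removing small fixed balls around the $q_i$. On
$L'$, the metric $g_*$ is within $O(s)$ of the conformally flat one. Put
$$
\ep=s^{1/2}\big(|v|+\|Y\|_{C^{2,1/2}(L')}\big).
$$

On a fixed ball in $E_2$ away from the necks, our equation reads as
$\cK Y=v_0(\hat h+o(1))+O(\ep)$ in $C^{1,1/2}$. The range of $\cK$ on the
ball is closed and does not contain $\hat h$. Hence $v_0=O(\ep)$, and so
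$\cK Y=h_v+O(\ep)$ on $L'$.

Consider this equation on the three fixed pieces of $L'$ which remain after
removing the necks. A change of shape of the torus is not in the range of
$\cK$, so that component of $v$ is $O(\ep)$. Let $\xi_1$ and $\xi_3$ be the
other two components. Up to $O(\ep)$, we then know $Y$ on each piece. On
$E_1$ it is $\psi_1\xi_1$ plus a translation of $\R^2$, on $E_2$ it is
$\psi_3\xi_3$, and on $S$ it is zero.

The conformal Killing equation is of finite type, and the necks have length
$O(\log(1/b))$. Integrating its prolongation along the necks, we see that
$\xi_1$, $\xi_3$ and the translation are $O(b^{-C}\ep)$, for a constant $C$
which is independent of the choice of $s$. The same bound then holds for $Y$
on all of $L'$. Since $b^{-C}s^{1/2}\to0$, it follows that $v=0$, $v_0=0$ and
$Y=0$ on $L'$. A conformal Killing field which vanishes on an open set is
zero, so $Y=0$.
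\end{proof}

\subsection{Scalar curvature and the proof of the theorem}\label{5.4}
We first show that the Yamabe form of $g_*$ is positive. Choose a partition
$\sum\psi_j^2=1$ on $M$, with one function for each neck and one for each of
the pieces $X$, $S$ and $\CP$. The latter functions extend at most to the
middle of the adjacent necks. We can arrange that
$|\nabla\psi_j|\lesssim1/\log(1/m)$. Then
$$
\cY(f)=\sum\cY(\psi_jf)-\int\sum|\nabla\psi_j|^2f^2 .
$$

On the necks, and on $S$ and $\CP$, the Yamabe form is uniformly coercive. On
$X$, we use part (3) of Lemma \ref{2.4}. By the Hardy inequality at the
gluing points, these estimates also control the cylindrical $H^1$--norms. The
metrics involved differ from $g_0$ by $O(s^{1/2})$, up to conformal factors.
So for $g_0$ we obtain
$$
\cY(f)\geq\Big(\frac{c}{\log t}-\frac{C}{\log^2(1/m)}-Cs^{1/2}\Big)
\int\rho^{-K}(|\nabla f|^2+f^2).
$$
Since $\|h_*\|_{2K}=O(s)$, the same estimate holds for $g_*$. The coefficient
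is positive for small $m$, because $\log t\asymp\log(1/m)$. Rescaling by the
square of the first eigenfunction of the conformal Laplacian, we obtain a
metric of positive scalar curvature.

The orbifold fundamental group of $M$ is $G*\Z*\Ga_3$, which is virtually
free. The universal cover is a tree of spheres and copies of $\CP$. Choose a
torsion free normal subgroup of finite index on which $\chi$ is trivial. The
corresponding cover $\hat M$ is a closed manifold, and it is a connected sum
of copies of $S^1\times S^3$ and $\CP$. Each point of $\mathcal C$ gives an
ASD conformal structure on $\hat M$ with positive Yamabe constant. By
elliptic regularity, this structure is smooth after a diffeomorphism.

Since $\mathcal C$ is connected, Proposition \ref{5.2} provides a zero of
$\ka_*D_*h_0$ in $\mathcal C$ which is a limit of points where this element
does not vanish. By Proposition \ref{5.3}, the corresponding structure on
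$\hat M$ has $H^2\neq0$. This is the first assertion of Theorem \ref{2.1}.

For the second assertion, recall from \cite{KK} that nearby ASD structures
correspond to the zeros of a real analytic Kuranishi map $H^1\to H^2$. Their
obstruction spaces are the cokernels of its differential. If this map
vanished identically, then $\dim H^2$ would be locally constant on
$\mathcal C$. Under the deck group, each isotypic component of $H^2$ has
upper semicontinuous dimension, so each of these dimensions would be locally
constant as well. By our choice of the point and Proposition \ref{5.3}, this
fails for the odd component.

Hence the Kuranishi map has a non--zero homogeneous term of lowest order. An
element of $H^1$ on which this term does not vanish is not tangent to any
curve of ASD structures. This completes the proof of Theorem \ref{2.1}.

\medskip

The handle is essential to the construction, so the question remains whether
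there is a simply connected counterexample. We also obtain no explicit bound
on the Betti numbers of $\hat M$, since the integers $k$ and $\nu$ in
\ref{4.3} come from a compactness argument.

\end{document}
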